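\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
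\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ddiv}{div}

\title{Semiampleness of the moduli part over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The B-Semiampleness Conjecture, now a theorem of Bakker, Filipazzi, Mauri and Tsimerman, concerns fibrations over normal varieties. We remove normality. The Hodge line bundle of a projective family of semi-log canonical Calabi--Yau pairs is semiample over every base of finite type over $\C$, which may be reducible, non-reduced, non-proper or an algebraic stack. As a consequence, moduli spaces of klt Calabi--Yau pairs have Baily--Borel type compactifications without being normalised.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that $f\colon(X,\Delta)\to Y$ is an lc-trivial fibration between normal complex projective varieties, with $\Delta$ effective over the generic point of $Y$. Its canonical bundle formula
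$$K_X+\Delta\sim_\Q f^*(K_Y+B_Y+M_Y)$$
separates the contribution $B_Y$ of the singular fibres from the \emph{moduli part} $M_Y$. The base is an \emph{Ambro model} if the moduli part on every higher birational model is the pullback of $M_Y$. Prokhorov and Shokurov conjectured that $M_Y$ is then semiample \cite[Conjecture 7.13]{PS09}.

Floris and Lazi\'c showed that, granted the conjecture in dimension $\dim Y-1$, the moduli part is semiample on the normalisation of every prime divisor over an Ambro model \cite[Theorem A]{FL19}. Floris then studied reducible divisors in low dimensions \cite{Flo23}. The conjecture itself was proved by Bakker, Filipazzi, Mauri and Tsimerman \cite[Theorem 1.5]{BFMT25}. See also \cite{HLS26a}, which includes an effective statement for big boundaries, and \cite{HLS26b} for uniform bounds on denominators.

When all fibres are semi-log canonical (slc), the term $B_Y$ disappears and the formula becomes
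\begin{equation}\label{eq:hodge}
\omega_{X/Y}^{[r]}(r\Delta)\simeq f^*L
\end{equation}
for a line bundle $L$, the \emph{Hodge bundle}, which represents $rM_Y$. This makes sense over any base. That generality is needed for moduli spaces, since singular Calabi--Yau varieties can have obstructed deformations.

The theorem of \cite{BFMT25} shows that $L$ is semiample on the normalisation of the base. Accordingly, the Baily--Borel compactification for the Hodge bundle in \cite[Theorem 1.7]{BFMT25} is constructed for normal stacks, and moduli spaces of singular Calabi--Yau varieties are normalised first. In characteristic zero, semiampleness does not descend from the normalisation and does not lift to thickenings: non-torsion line bundles of degree zero on nodal, cuspidal or double curves already show this. For moduli of boundary polarised surface pairs, positivity of the Hodge bundle was obtained in \cite{ABB23,BL24}.

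\medskip
\noindent{\bf\large The content of the paper.}
We prove that no assumption on the base is needed. A \emph{Calabi--Yau family of index $r$} is a projective family of connected slc pairs satisfying \eqref{eq:hodge}; see Definition \ref{dfn:family}.

\begin{thmA}\label{thm:main}
Let $\cS$ be an algebraic stack of finite type over $\C$, and let $f\colon X\to\cS$ be a Calabi--Yau family of index $r$ with Hodge bundle $L$. Then there are a morphism $\psi\colon\cS\to P$ to a projective scheme, an ample line bundle $A$ on $P$ and an integer $m>0$ with the following properties.
\begin{enumerate}
\item[(i)] We have $L^{m}\simeq\psi^*A$. In particular, $L$ is semiample.
\item[(ii)] Consider an lc-trivial fibration over a normal projective variety $Y$ which, over a dense open subset $Y^\circ$, is the pullback of $f$ by a morphism $Y^\circ\to\cS$. If $Y^\circ\to P$ extends to a morphism $\psi_Y\colon Y\to P$, then $Y$ is an Ambro model and $rmM_Y\sim_\Q\psi_Y^*A$.
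\end{enumerate}
\end{thmA}

Part (ii) says that $\psi$ also computes the moduli part at infinity, so the theorem has content even when $\cS$ is affine. Theorem \ref{thm:main} contains the B-Semiampleness Conjecture, and hence \cite[Theorem A]{FL19}. It does not give a new proof of that conjecture, as \cite{BFMT25} is our starting point.

We note two consequences.

\begin{corA}\label{cor:proper}
If a Deligne--Mumford stack $\cS$, proper over $\C$, carries a Calabi--Yau family, then a power of the Hodge bundle descends to a globally generated line bundle on the coarse space of $\cS$.
\end{corA}

This applies to every proper scheme. It also applies to the moduli spaces of polarised slc Calabi--Yau pairs of \cite{KX20,Bir22}, with any scheme structure for which the universal family satisfies \eqref{eq:hodge}.

\begin{corA}\label{cor:BB}
Let $\cS$ be a separated Deligne--Mumford stack of finite type over $\C$ with coarse space $S$. Suppose that $\cS$ carries a Calabi--Yau family with klt fibres, which is not isotrivial over any curve mapping non-trivially to $S$. Then $S$ is a dense open subscheme of a projective scheme $\overline S$ such that Theorem \ref{thm:main} holds for the morphism $\cS\to\overline S$.
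\end{corA}

The slc condition cannot be dropped, since every line bundle is the Hodge bundle of a family of cuspidal cubics. The integer $m$ depends on the family, and we make no claim about the effective part of \cite[Conjecture 7.13]{PS09}.

\medskip
\noindent{\bf\large A semiampleness criterion.}
For a line bundle $L$ on $S$, let $B_S$ be the complement of the zero section in $L^{-1}$, so that sections of powers of $L$ are functions on $B_S$. Two points of $B_S$ lie in the same \emph{class} if they are equal or are joined by a connected complete curve. For a subvariety $T\subseteq S$, let $\kappa(T,L)$ be the Iitaka dimension of $L$ on the normalisation of $T$.

\begin{thmA}\label{thm:criterion}
A line bundle $L$ on a proper algebraic space $S$ over $\C$ is semiample if and only if:
\begin{enumerate}
\item[(a)] $L$ is semiample on the normalisation $S^\nu$ of $S_\red$;
\item[(b)] every class is a complete algebraic subset of $B_S$;
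\item[(c)] for every subvariety $T\subseteq S$ there is a Zariski dense set of smooth points $b\in B_T$ such that the holomorphic functions defined near the class of $b$ in $B_S$, restricted to $B_T$, have rank $\kappa(T,L)+1$ at $b$.
\end{enumerate}
\end{thmA}

Here the rank is the dimension of the span of the differentials. The functions in (c) must exist on the possibly non-reduced space $B_S$, but nothing is asked of them in directions transverse to $T$.

\medskip
\noindent{\bf\large Sketch of the proof.}
For a proper base we verify the three conditions. Condition (a) is \cite{BFMT25}. For (b), we show in Section \ref{sec:sources} that the residue of the volume form on a minimal log canonical centre is constant on classes, and that only finitely many classes of $B_{S^\nu}$ share a residue. The functions in (c) are periods. In Section \ref{sec:periods} we construct them from the cohomology of the total space of a cyclic cover over an entire class, and this construction works over non-reduced bases.

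The criterion is proved in Section \ref{sec:criterion}. Each obstruction to gluing or lifting sections is a derivation of a section ring into a bimodule, and we show that the ring is finite over the kernel of any such derivation which kills the periods. In Section \ref{sec:general}, one more application of this result and the proper moduli spaces of Koll\'ar--Xu and Birkar remove the properness assumption.

Several ideas come from earlier work. The passage to minimal centres is that of \cite{FG14a,FL19}. Koll\'ar's sources and pluricanonical representations are used in \cite{BFMT25} to control monodromy, as they are here. Local period functions are combined with algebraic sections, one stratum at a time, in \cite{BBT23,BFMT25}, by o-minimal methods; \cite{BBT23} also treats non-reduced period images. The gluing arguments are modelled on \cite{Kee99,Kol12}.

\section{Preliminaries}

All spaces and stacks are of finite type over $\C$, and points are closed unless they are called generic. Varieties are integral. We follow \cite{Kol13} for singularities of pairs and \cite{FL19} for lc-trivial fibrations.

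\subsection{Cones}\label{subsec:cones}

A \emph{cone} is a scheme $C=\Spec R$, where $R=\bigoplus_{m\geq0}R_m$ is a finitely generated graded algebra with $\dim_\C R_0<\infty$. We put $C^\times=C\setminus V(R_+)$. The ring $R$ is finite over a graded subalgebra $R'$ if and only if $R'_+$ has no common zero on $C^\times$. In that case $R'$ is finitely generated.

Let $L$ be semiample on a proper algebraic space $S$. Then $R(S)=\bigoplus_{m\geq0}H^0(S,L^m)$ defines a cone $C$, and $\bigoplus_{m\geq0}H^i(S,\cF\otimes L^m)$ is a finite $R(S)$-module for every coherent sheaf $\cF$. The natural morphism
$$\varphi\colon B_S\to C^\times$$
is proper, and $\varphi_*\OO=\OO$ both algebraically and analytically. Its fibres are therefore exactly the classes.

The next lemma is due to Grothendieck.

\begin{lem}\label{lem:chain}
Let $R\subseteq R^0$ be a finite extension of noetherian rings, and define
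$$R^{i+1}=\{a\in R^i\mid a\otimes1=1\otimes a\text{ in }R^i\otimes_RR^i\}.$$
Then $R^i=R$ for $i\gg0$.
\end{lem}

\begin{proof}
The supports of the modules $R^i/R$ stabilise. If the limit is not empty, localise at one of its generic points. For large $i$ the modules $R^i/R$ are then nonzero and of finite length, so $R^{i+1}=R^i\neq R$ for some $i$. The equality means that $R^i\otimes_RR^i=R^i$. Hence the closed fibre of $R^i$ has dimension one, and $R^i=R$ by Nakayama's lemma, a contradiction.
\end{proof}

\subsection{Calabi--Yau families}

\begin{dfn}\label{dfn:family}
A \emph{Calabi--Yau family of index $r$} over an algebraic stack $\cS$ consists of:
\begin{enumerate}
\item[(a)] a flat proper representable morphism $f\colon X\to\cS$ which admits an $f$-ample line bundle, and whose fibres are connected and demi-normal of dimension $n$;
\item[(b)] a line bundle $L$ on $\cS$ and a homomorphism $\theta\colon\omega_{X/\cS}^{\otimes r}\to f^*L$.
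\end{enumerate}
For every point $s$ we require that $\theta_s$ is an isomorphism at the generic points of $X_s$ and of its double locus, and that $(X_s,\Delta_s)$ is slc, where $\Delta_s=\frac1r\ddiv\theta_s$.
\end{dfn}

A projective locally stable family in the sense of \cite{Kol23}, with connected fibres and satisfying \eqref{eq:hodge}, gives such data. We can replace $(r,L,\theta)$ by $(kr,L^k,\theta^k)$, so \emph{we always take $r$ even}. We also take $n\geq1$, since $L$ is trivial if $n=0$.

The sheaf $\omega_{X/\cS}$ and the trace map $R^nf_*\omega_{X/\cS}\to\OO_\cS$ commute with base change. Moreover, $\omega_{X/\cS}$ and $\OO_X$ are the direct images of their restrictions to any open set whose complement has codimension at least two in every fibre, for instance the locus where $f$ is a local complete intersection. See \cite{KK20} and \cite[\S2.5]{Kol23}.

A point $b\in B_\cS$ over $s$ is a trivialisation of $L_s$. It determines a rational $r$-canonical form $\Omega_b=\theta_s^{-1}(1)$ on $X_s$ with divisor $-r\Delta_s$.

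\subsection{Hodge theory}\label{subsec:hodge}

We use the mixed Hodge structures of \cite{Del}. If $V$ is a proper algebraic space, the projection to $\Gr_F^0$ has a functorial factorisation
\begin{equation}\label{eq:grF}
H^n(V,\C)\to H^n(V,\OO_V)\to\Gr_F^0H^n(V,\C).
\end{equation}
Indeed, the last group is $H^n(V_\bullet,\OO)$ for a smooth proper hypercover $V_\bullet\to V$. In particular, the second map is surjective.

For a smooth projective $F$ of pure dimension $d$, the \emph{transcendental lattice} is the smallest saturated Hodge substructure of $H^d(F,\Z)/\mathrm{torsion}$ whose complexification contains $H^{d,0}$. It consists of primitive classes, and together with its cup product it is a birational invariant.

\begin{thm}[{\cite[Theorem 1.1]{CDK95}}]\label{thm:CDK}
Consider a polarised integral variation of Hodge structure of weight zero on a smooth variety $Z$, and fix $K>0$. The pairs $(z,u)$, where $u$ is an integral Hodge class at $z$ of norm at most $K$, form an algebraic set which is finite over $Z$.
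\end{thm}

\section{Canonical bundle formula and sources}\label{sec:sources}

In this section $\cS$ is a proper Deligne--Mumford stack with a Calabi--Yau family, and $S$ is its coarse space. After increasing $r$, the bundle $L$ descends to $S$. We verify conditions (a) and (b) of Theorem \ref{thm:criterion}. Recall that a morphism from a complete variety to $S$ lifts to $\cS$ on some smooth projective alteration.

\begin{lem}\label{lem:normal}
Let $T\to\cS$ be a morphism from a smooth projective variety such that the components of the generic fibre of $X_T\to T$ are geometrically irreducible. Let $(X_1,\Delta_1)$ be a component of the normalisation of $X_T$, with its crepant boundary. Then $T$ is an Ambro model of $(X_1,\Delta_1)\to T$, and $rM_T\sim_\Q L_T$.

Consequently, $L$ is semiample on $S^\nu$.
\end{lem}

\begin{proof}
We have $r(K_{X_1/T}+\Delta_1)\sim L|_{X_1}$. The pullback of a prime divisor $D\subseteq T$ is reduced, and over the generic point of $D$ its log canonical threshold is $1$ by inversion of adjunction. So the discriminant vanishes. The same holds on every smooth higher model of $T$, which gives the first assertion.

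By \cite[Theorem 1.5]{BFMT25}, the bundle $L_T$ is semiample. Semiampleness descends along proper surjections of normal spaces, by Stein factorisation and norms; compare \cite[Lemma 2.1]{FL19}. Apply this to alterations of the components of $S^\nu$.
\end{proof}

Call a nonzero rational $r$-canonical form \emph{log canonical} if its pole order along every divisor on every birational model is at most $r$. Along a pole of order $r$ it has a residue, which is again log canonical. There is no sign ambiguity, because $r$ is even. Taking residues until no pole of order $r$ remains, we reach a \emph{terminal residue} $(F,\Omega_F)$. Two of these are \emph{equivalent} if a birational map identifies their forms.

The following is Koll\'ar's theorem on sources, including its compatibility with Poincar\'e residues \cite[Theorems 4.40 and 4.45]{Kol13}.

\begin{thm}\label{thm:kollar}
Let $(Y,\Gamma)$ be a log canonical pair with $\Gamma\geq0$, and let $\Omega$ be an $r$-canonical form with divisor $-r\Gamma$.
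\begin{enumerate}
\item[(i)] If $Y$ is projective, all terminal residues of $\Omega$ are equivalent. They are represented by the residue on any minimal log canonical centre of a dlt modification, which is a klt Calabi--Yau pair. Here a klt pair counts as its own minimal centre.
\item[(ii)] If $Y\to T$ is a projective contraction to a smooth curve and the fibre over $t$ lies in $\lfloor\Gamma\rfloor$, then all terminal residues with centre over $t$ are equivalent.
\end{enumerate}
\end{thm}

A fibre $X_s$ is connected in codimension one, and the residues of $\Omega_b$ on the two branches of its double locus agree. So the terminal residues of $\Omega_b$ on all components are equivalent. We call their equivalence class the \emph{source} of $b\in B_S$.

Adjoining an $r$-th root of $\Omega_F$ and resolving gives a smooth projective, possibly disconnected, $\widehat F$ with a top form $\zeta$. This form is holomorphic, since all poles of $\Omega_F$ have order less than $r$. We call $(\widehat F,\zeta)$ a \emph{root cover} of the source.

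\begin{lem}\label{lem:ambro}
Let $Z\to B_S$ be a morphism from a variety, and let $T$ be the closure of its image in $S$. After replacing $Z$ by a smooth variety \'etale over it, the following hold.
\begin{enumerate}
\item[(i)] The sources of the points of $Z$ form a family of klt Calabi--Yau pairs, whose moduli b-divisor is the pullback of $\frac1rL$. If $\kappa(T,L)=0$, this family of pairs is a product.
\item[(ii)] Their root covers form a smooth projective family $(\widehat F_z,\zeta_z)$. In a local flat trivialisation of its middle cohomology, the map $z\mapsto\C[\zeta_z]$ has generic rank $\kappa(T,L)$.
\end{enumerate}
\end{lem}

\begin{proof}
Spread out a dlt modification of a component of the normalised geometric generic fibre, a minimal centre on it, and a root cover. Passing to a minimal centre does not change the moduli b-divisor, by the proof of \cite[Theorem 1.1]{FG14a} or of \cite[Theorem 5.2]{FL19}. So this b-divisor is the pullback of $\frac1rL$ by Lemma \ref{lem:normal}, and its Iitaka dimension is $\kappa(T,L)$.

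By \cite[Theorems 2.2 and 3.3]{Amb05}, this Iitaka dimension is the generic rank of the Kodaira--Spencer map, and up to a generically finite base change the family is pulled back from a base of that dimension. By \cite[Proposition 2.1]{Amb05}, the Kodaira--Spencer map generically has the same kernel as the differential of $z\mapsto\C[\zeta_z]$.
\end{proof}

\begin{lem}\label{lem:constant}
Points in the same class have the same source.
\end{lem}

\begin{proof}
It suffices to consider a morphism $T\to B_\cS$ from a smooth projective curve, which we may replace by a finite cover. The bundle $L_T$ is trivialised, so we have a relative form $\Omega$ on the variety $X_1$ of Lemma \ref{lem:normal}. By Lemma \ref{lem:ambro}(i), we may assume that a terminal residue of $\Omega$ on the generic fibre is $(F\times\Spec\C(T),\,h\Omega_F)$, where $(F,\Omega_F)$ is defined over $\C$ and $h\in\C(T)^\times$.

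Let $t\in T$ have local coordinate $u$. The form $\Theta=\Omega\otimes(du/u)^r$ on $X_1$ is log canonical over a neighbourhood of $t$, by inversion of adjunction. Hence so is its iterated residue $h\Omega_F\otimes(du/u)^r$ on $F\times T$, and therefore $h$ has no pole at $t$. As $t$ is arbitrary, $h$ is constant.

One more residue shows that $(F,h\Omega_F)$ is a terminal residue of $\Theta$ over $t$. If instead we first take the residue along a component of the fibre over $t$, we arrive at the source of $t$. By Theorem \ref{thm:kollar}(ii), that source is $(F,h\Omega_F)$, independently of $t$.
\end{proof}

\begin{pro}\label{pro:complete}
Every class is a complete algebraic subset of $B_S$.
\end{pro}

\begin{proof}
Let $\varphi\colon B_{S^\nu}\to C^\times$ be as in \S\ref{subsec:cones}, with $C=\Spec R(S^\nu)$. Fix a source $(F,\Omega_F)$, and let $\Sigma\subseteq B_{S^\nu}$ be the set of points with this source. The preimage in $B_{S^\nu}$ of a class is a union of fibres of $\varphi$. By Lemma \ref{lem:constant}, it is therefore enough to show that $\varphi(\Sigma)$ is finite.

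\medskip
\emph{Step 1.}
We show that $\Sigma$ has finite image in $\Proj R(S^\nu)$. Let $Z$ be a component of the Zariski closure of $\Sigma$, and modify it as in Lemma \ref{lem:ambro}. The points coming from $\Sigma$ remain Zariski dense.

Let $(\widehat F,\zeta)$ be a root cover of $(F,\Omega_F)$, and let $E$ be its transcendental lattice. For each $z\in\Sigma$, a birational map gives an isometric embedding of integral Hodge structures
$$u_z\colon E\to H^{\dim F}_{\mathrm{prim}}(\widehat F_z)\qquad\text{with}\qquad u_z[\zeta]=[\zeta_z].$$
The $u_z$ are Hodge classes of one fixed norm in the variation $\Hom(E,H^{\dim F}_{\mathrm{prim}})$. By Theorem \ref{thm:CDK}, after a further generically finite base change there is a flat section $u$ which equals $u_z$ at a Zariski dense set of these points.

The flat section $u[\zeta]$ of the de Rham bundle is algebraic, by regularity of the Gauss--Manin connection. It agrees with the algebraic section $[\zeta_z]$ on a dense set, hence everywhere. By Lemma \ref{lem:ambro}(ii), the image of $Z$ in $\Proj R(S^\nu)$ is a point.

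\medskip
\emph{Step 2.}
A fibre of $C^\times\to\Proj R(S^\nu)$ is a $\C^\times$-orbit, and the action of $\C^\times$ rescales the form in the source. The constants $\alpha$ for which $(F,\alpha\Omega_F)$ is equivalent to $(F,\Omega_F)$ form the image of the log pluricanonical representation of a klt Calabi--Yau pair. This image is finite by \cite[Theorem 1.1]{FG14b}. So $\varphi(\Sigma)$ meets each orbit in a finite set.
\end{proof}

\section{A semiampleness criterion}\label{sec:criterion}

In this section we prove Theorem \ref{thm:criterion}. Fix a set $\Pi$ and, for each $e\in\Pi$, a set $\Lambda_e$. In the applications, $\Pi$ is the set of classes and $\Lambda_e$ is a set of holomorphic functions defined near $e$.

\begin{dfn}
A \emph{marking} of a cone $C$ consists of a map of sets $\pi\colon C^\times(\C)\to\Pi$ with finite fibres, and of germs $g_x\in\OO^\an_{C,x}$ for all $x\in C^\times$ and $g\in\Lambda_{\pi(x)}$, subject to the following condition.
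\begin{enumerate}
\item[(N)] Every homogeneous subvariety $W\subseteq C$ meeting $C^\times$ has a Zariski dense set of smooth points $x$ at which the germs $g_x|_W$ include a system of local coordinates.
\end{enumerate}
\end{dfn}

A finite graded morphism pulls back a marking to a marking, because dominant finite morphisms of varieties are generically \'etale.

Let $C=\Spec R$. By a \emph{bimodule} we mean a graded $R\otimes_\C R$-module $M$ which is finite over each of the two factors. Its support lies in $C\times C$ and is finite over both factors. A \emph{derivation} is a $\C$-linear map $\delta\colon R\to M$ of degree zero such that
$$\delta(ab)=a\delta(b)+\delta(a)b.$$
Equivalently, $\delta(a)=\tilde\delta(a\otimes1-1\otimes a)$ for a graded $R\otimes R$-linear map $\tilde\delta\colon I\to M$, where $I$ is the ideal of the diagonal. The kernel of $\delta$ is a graded subalgebra. Examples are ordinary derivations and differences of two finite homomorphisms.

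\begin{dfn}\label{dfn:compatible}
A derivation on a marked cone is \emph{compatible} if for every $(x,y)\in\Supp M$ with $x,y\in C^\times$ we have $\pi(x)=\pi(y)$, and
$$\tilde\delta(g_x\otimes1-1\otimes g_y)=0\quad\text{in }M^\an_{(x,y)}\quad\text{for all }g\in\Lambda_{\pi(x)}.$$
\end{dfn}

Compatibility is preserved when $M$ is replaced by a quotient, or by a sub-bimodule containing $\delta(R)$. It is also preserved by restriction to a subalgebra over which $R$ is finite and from which the marking is pulled back.

\begin{pro}\label{pro:kernel}
Let $\delta\colon R\to M$ be a compatible derivation on a marked cone $C=\Spec R$, and put $R'=\ker\delta$. Then $R$ is finite over $R'$, and the marking is pulled back from $\Spec R'$.
\end{pro}

\begin{proof}
\emph{Step 1.}
We first show that the second assertion follows from the first. We may assume that $M=\tilde\delta(I)$. The two actions of $R'$ on $M$ then agree, and $0\to R'\to R\to M$ is an exact sequence of finite $R'$-modules. Analytifying at a point $z\in(\Spec R')^\times$ gives an exact sequence
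$$0\to\OO^\an_z\to\prod_{x\mapsto z}\OO^\an_x\to\prod_{x,y\mapsto z}M^\an_{(x,y)},$$
whose last map sends $(a_x)$ to $\big(\tilde\delta(a_x\otimes1-1\otimes a_y)\big)$.

By compatibility, the characteristic function of each fibre of $\pi$ lies in the kernel. A local ring has no non-trivial idempotents, so $\pi$ is constant over $z$. The tuples $(g_x)$ lie in the kernel too, and define germs $g_z$. Condition (N) descends by generic \'etaleness.

\medskip
\emph{Step 2.}
We prove finiteness by induction on $d=\dim\Supp M$, for all marked cones at once. If $d\leq0$, then $M$ has finite dimension over $\C$. So $\delta$ vanishes in large degrees, and we are done.

In general, choose a filtration $M=M_0\supseteq M_1\supseteq\dots\supseteq M_l=0$ by sub-bimodules such that each quotient is a torsion-free module on a homogeneous subvariety of $C\times C$. Put $R_{(i)}=\delta^{-1}(M_i)$. Then $R_{(i+1)}$ is the kernel of the derivation $R_{(i)}\to M_i/M_{i+1}$.

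Treating these derivations in turn and using Step 1, we may assume that $M$ is a torsion-free module on a homogeneous subvariety $\Gamma\subseteq C\times C$ of dimension $d>0$.

\medskip
\emph{Step 3.}
Assume that $\Gamma$ lies in the diagonal, and identify it with $W=V(\mathfrak p)\subseteq C$. Then $\delta$ is an ordinary derivation and $\mathfrak pM=0$. Hence $\delta|_{\mathfrak p}$ is $R$-linear and $\mathfrak p^2\subseteq R'$.

Consider the induced compatible derivation
$$\bar\delta\colon R/\mathfrak p\to M/\delta(\mathfrak p).$$
By (N), it kills a system of local coordinates at some smooth point of $W$. So the associated linear map $\Omega^1_W\to M/\delta(\mathfrak p)$ vanishes generically. Its image has support of dimension less than $d$, and by induction $R/\mathfrak p$ is finite over $\ker\bar\delta$.

Every homogeneous element of $\ker\bar\delta$ lifts to $R'$, so $R'_+$ has no common zero on $W\cap C^\times$. It has none on $C^\times\setminus W$ either, because $\mathfrak p^2\subseteq R'$.

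\medskip
\emph{Step 4.}
Assume from now on that $\Gamma$ does not lie in the diagonal, and let $u,v\colon\Gamma\to C$ be the projections. At the generic point of $\Gamma$ the ideal $I$ is the unit ideal. Thus $\delta(a)=(u^*a-v^*a)\mu$ for some $\mu\in M\otimes\C(\Gamma)$, and we may assume that $\mu\neq0$. Since $M$ is torsion-free,
$$R'=\{a\in R\mid u^*a=v^*a\},$$
and the two pullbacks of the marking to $\Gamma$ coincide.

The ideal of $u(\Gamma)\cup v(\Gamma)$ lies in $R'$. We may therefore replace $C$ by this union, which is reduced of pure dimension $d$. Let $\overline C=\Spec\overline R$ and $\overline\Gamma$ be the normalisations. The projections lift to finite morphisms $\overline\Gamma\to\overline C$, each dominating a component. Let $\overline R'\subseteq\overline R$ be the equaliser of their pullbacks.

We claim that $\overline R$ is finite over $\overline R'$. The equivalence relation $\sim$ generated by $\overline\Gamma$ has finite classes on $\overline C^\times$, since they lie in fibres of $\pi$. Its graph is a countable union of subvarieties of $\overline C\times\overline C$, each finite over both factors. Only finitely many of them have dimension $d$, since otherwise a very general point of some component would have an infinite class.

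For $a\in\overline R$, the coefficients of the polynomial
$$\prod_{y\sim x}\big(t-a(y)\big),\qquad x\text{ very general},$$
are thus rational functions of $x$ which are integral over $\overline R$. They are regular by normality, and they lie in $\overline R'$. As $a$ is a root of this polynomial, the claim follows. By Step 1, the marking of $\overline C$ descends to $\Spec\overline R'$.

\medskip
\emph{Step 5.}
Let $\overline R=R^0\supseteq\dots\supseteq R^k=R$ be the chain of Lemma \ref{lem:chain}, with the markings pulled back from $C$. The ring $R^{i+1}$ is the kernel of the derivation
$$\delta_i\colon R^i\to\ker(R^i\otimes_RR^i\to R^i),\qquad a\mapsto a\otimes1-1\otimes a.$$
It is compatible because the marking comes from $C$. Its target is supported over the non-normal locus of $C$, hence in dimension less than $d$.

Apply the induction hypothesis successively to the restrictions of $\delta_i$ to $\overline R'\cap R^i$, for $i=0,\dots,k-1$. At each stage the markings of $\overline R'\cap R^i$ and of $R^i$ match, since both induce that of $\overline R$. We conclude that $\overline R'$ is finite over $\overline R'\cap R=R'$. With Step 4, this shows that $R$ is finite over $R'$.
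\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The conditions are necessary by \S\ref{subsec:cones}. Conversely, assume that they hold. Let $\Pi$ be the set of classes, and let $\Lambda_e$ be sets of functions which suffice for (c).

\medskip
\emph{Step 1.}
Let $S'\to S$ be a finite morphism such that $L$ is semiample on $S'$. We mark the cone $C=\Spec R(S')$ using $\varphi\colon B_{S'}\to C^\times$.

The fibre $\varphi^{-1}(x)$ maps into a single class, which we call $\pi(x)$. Each $g\in\Lambda_{\pi(x)}$ pulls back to a function near this fibre, hence defines a germ $g_x$. By (b), the preimage of a class in $B_{S'}$ is complete, so its image in the affine scheme $C$ is finite. Thus $\pi$ has finite fibres.

A homogeneous subvariety $W$ meeting $C^\times$ is dominated by $B_{T'}$ for a subvariety $T'\subseteq S'$. If $T$ is the image of $T'$ in $S$, then $\dim W=\kappa(T,L)+1$. So (N) follows from (c).

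\medskip
\emph{Step 2.}
Lemma \ref{lem:chain} gives finite morphisms $S^\nu=S_0\to S_1\to\dots\to S_k=S_\red$ such that $R(S_{i+1})$ is the kernel of
$$\mathrm{pr}_1^*-\mathrm{pr}_2^*\colon R(S_i)\to R(S_i\times_SS_i).$$
Suppose that $L$ is semiample on $S_i$. Then this map is a derivation into a bimodule, and it is compatible because classes and functions come from $B_S$. By Proposition \ref{pro:kernel}, $L$ is semiample on $S_{i+1}$. Starting from (a), we find that $L$ is semiample on $S_\red$.

\medskip
\emph{Step 3.}
Let $S_\red\subseteq S'\subseteq S''\subseteq S$ be closed subspaces such that the ideal $\mathcal I$ of $S'$ in $S''$ has square zero, and suppose that $L$ is semiample on $S'$. The connecting homomorphism
$$\delta\colon R(S')\to\bigoplus_{m\geq0}H^1(S',\mathcal I\otimes L^m)$$
is an ordinary derivation into a finite module. By GAGA, its analytification over $C^\times$ is the obstruction $\OO_C^\an\to R^1\varphi^\an_*(\mathcal I\OO^\an_{B_{S''}})$ to lifting functions from $B_{S'}$ to $B_{S''}$. The functions in $\Lambda_e$ do lift, so $\delta$ is compatible.

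By Proposition \ref{pro:kernel}, the sections of positive powers of $L$ which lift to $S''$ have no common zero. After finitely many such steps we reach $S$.
\end{proof}

\section{Semiampleness over proper bases}\label{sec:periods}

We return to the setting of Section \ref{sec:sources} and construct the functions required by condition (c).

\subsection{Periods}

Write $\omega$ for the relative dualising sheaf of the family over $B_\cS$. There $L$ is trivialised, so $\theta$ is a symmetric map $\omega^{\otimes r}\to\OO$. Consider the finite $\Z/r$-graded algebra
$$\cA=\Sym(\omega)\big/\big(\sigma_1\cdots\sigma_r-\theta(\sigma_1\otimes\dots\otimes\sigma_r)\big).$$
Its degree one part is $\cA_1=\omega$. Indeed, $\omega\to\cA_1$ is surjective, and contracting groups of $r$ factors by $\theta$ defines an inverse. This inverse is well defined on the locus where $\omega$ is invertible, and hence everywhere.

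The morphism $\Spec\cA\to B_\cS$ is projective and commutes with base change. Let $V_b$ be its fibre over a point $b$ lying over $s$. The group $\mu_r$ acts on $V_b$, and we denote by $\chi$ the character of $\cA_1$. The preimage $V_b^\circ\subseteq V_b$ of the smooth locus of $X_s\setminus\Supp\Delta_s$ is an \'etale $\mu_r$-cover. It carries a tautological $n$-form $\eta_b$ with $\eta_b^r=\Omega_b$.

The projection to $\cA_1$ and the trace map give a functional $\tau_b\colon H^n(V_b,\OO)\to\C$. Over the smooth locus of $X_s\setminus\Supp\Delta_s$, the projection sends a function $h$ to $\frac1r$ times the trace of $h\eta_b$. So, up to a fixed nonzero constant, the composite
\begin{equation}\label{eq:integral}
H^n_c(V_b^\circ,\C)\to H^n(V_b,\C)\to H^n(V_b,\OO)\xrightarrow{\ \tau_b\ }\C
\qquad\text{is}\qquad \gamma\mapsto\int_{V_b^\circ}\gamma\wedge\eta_b.
\end{equation}

Let $q\colon V\to B_S$ be the morphism of coarse spaces induced by $\Spec\cA\to B_\cS$. Pushforward to a coarse space is exact on coherent sheaves, so the relative trace gives a map $\tau\colon R^nq_*\OO_V\to\OO_{B_S}$.

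A class $e$ is compact by Proposition \ref{pro:complete}, and $q$ is proper. Hence every $\gamma\in H^n(q^{-1}(e),\C)$ extends over an analytic neighbourhood of $e$, uniquely as a germ. Applying
$$R^nq_*\C\to R^nq_*\OO_V^\an\xrightarrow{\ \tau\ }\OO^\an_{B_S}$$
gives a holomorphic function $\per(\gamma)$ near $e$ on the possibly non-reduced space $B_S$. We call it a \emph{period}.

\begin{rem}\label{rem:local}
For any Calabi--Yau family, the same construction associates to a class in $H^n(V_b,\C)$ a germ of a function at $b$, compatibly with base change. The germ of $\per(\gamma)$ at a point $b$ is the one associated to $\gamma|_{V_b}$.
\end{rem}

\subsection{The rank of the periods}

\begin{lem}\label{lem:image}
Let $e$ be the class of $b$, and let $I_b$ be the image of $H^n(q^{-1}(e),\Q)$ in $H^n(V_b,\Q)$. Then the $\chi$-eigenspace of $\Gr_F^0\big(H^n(V_b)/I_b\big)$ is zero.
\end{lem}

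\begin{proof}
The natural map from relative $n$-forms to $\omega$ is defined on the local complete intersection locus, and therefore extends over the whole family. Apply it to the $n$-th power of the first Chern class of an $f$-ample line bundle. We obtain a class in $H^n(\omega)$, and hence a class $c\in H^n(V,\OO_V)$.

The $\chi$-eigenspace of $H^n(V_b,\OO)$ is $H^n(X_s,\omega_{X_s})$. It is dual to $\Hom(\omega_{X_s},\omega_{X_s})=\C$. The restriction $c|_{V_b}$ spans it, since its trace is a nonzero multiple of the degree of $X_s$. By \eqref{eq:grF}, the image of $c$ spans the $\chi$-eigenspace of $\Gr_F^0H^n(V_b)$. By functoriality, this image comes from $\Gr_F^0H^n(q^{-1}(e))$.
\end{proof}

\begin{pro}\label{pro:rank}
The periods satisfy condition (c) of Theorem \ref{thm:criterion}.
\end{pro}

\begin{proof}
Fix a subvariety $T\subseteq S$. On $B_{T^\nu}$ the periods factor locally through the cone $\Spec R(T^\nu)$, so their rank is at most $\kappa(T,L)+1$. We prove the opposite inequality.

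\medskip
\emph{Step 1.}
Choose a smooth variety $Z$, \'etale over $B_T$, which lifts to $B_\cS$ and satisfies Lemma \ref{lem:ambro}. We freely replace $Z$ by varieties \'etale over it. We may then assume that the pairs $(V_z,V_z^\circ)$ form a topologically locally trivial family, and that the $V_z^\circ$ have compactifications forming a family with relative simple normal crossings boundary $G_z$.

Since the fibres of $f$ are slc, the form $\eta_z$ has at most logarithmic poles along $G_z$. Let $k$ be the largest number of its polar components passing through one point, and put $w=n-k$. Then
$$[\eta_z]\in F^n\cap W_{n+k}H^n(V_z^\circ,\C).$$
So the functional \eqref{eq:integral} kills $F^1$ and $W_{w-1}$ on $H^n_c(V_z^\circ)$. It induces a functional $\ell_z$ on
$$H_z=\Gr^W_wH^n_c(V_z^\circ).$$
The $H_z$ form a polarisable variation of Hodge structure with an action of $\mu_r$, and $\ell_z$ factors through the $\chi$-eigenspace of $\Gr_F^0H_z$.

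Fix a very general point $b\in Z$. Then every rational Hodge substructure of $H_b$ remains one under local parallel transport. Let $\xi$ be a tangent vector at $b$ which kills all periods attached to the class of $b$.

\medskip
\emph{Step 2.}
We claim that $\nabla_\xi\ell=0$, where $\nabla$ is the flat connection.

Let $J\subseteq H^n_c(V_b^\circ,\Q)$ be the preimage of $I_b$. It is a mixed Hodge substructure stable under $\mu_r$. Put $H'=\Gr_w^WJ$, and choose a $\mu_r$-stable decomposition of Hodge structures $H_b=H'\oplus H''$. By the choice of $b$, it extends to a flat decomposition into Hodge structures near $b$.

By Lemma \ref{lem:image} and strictness, the $\chi$-eigenspace of $\Gr_F^0H''$ vanishes at $b$, and therefore near $b$. So $\ell_z$ vanishes identically on $H''$.

On the other hand, the image in $H^n(V_b)$ of any $\gamma\in J$ is the restriction of a class $\gamma'$ on $q^{-1}(e)$, where $e$ is the class of $b$. By \eqref{eq:integral}, the integral of $\eta_z$ against the parallel transport of $\gamma$ is a constant multiple of $\per(\gamma')(z)$. Hence $\nabla_\xi\ell$ vanishes on $H'$, and the claim follows.

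\medskip
\emph{Step 3.}
By Poincar\'e duality, $\ell_z$ is the class of $\eta_z$ in $\Gr^W_{n+k}H^n(V_z^\circ)$. Let $G_z^{(j)}$ be the disjoint union of the closed strata of codimension $j$. In the weight spectral sequence, this class is represented by
$$\Res\eta_z\in H^{w,0}\big(G_z^{(k)}\big)$$
modulo the Gysin image of $H^{w-2}(G_z^{(k+1)})$. That image is a subvariation without a $(w,0)$-part, so $\Res\eta_z$ lies in a flat complement to it. Step 2 therefore gives $\nabla_\xi[\Res\eta]=0$.

Choose a stratum $F'_z$ which lies on $k$ polar components. The corresponding flag of divisors on the cover induces a flag of poles of order $r$ of $\Omega_z$. The resulting residue of $\Omega_z$ is terminal, because $\Res\eta_z$ is holomorphic. By Theorem \ref{thm:kollar}(i), it is the source of $z$.

Thus $F'_z$ is generically finite over a component of the root cover $\widehat F_z$, and $\Res\eta_z$ is a constant multiple of the pullback of $\zeta_z$. Pullback is injective on transcendental cohomology, and $\mu_r$ permutes the components of $\widehat F_z$ transitively. We conclude that $\nabla_\xi[\zeta]=0$.

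\medskip
\emph{Step 4.}
It follows that the rank of the periods at $b$ is at least the rank of $z\mapsto[\zeta_z]$. The projectivisation of this map has rank $\kappa(T,L)$ by Lemma \ref{lem:ambro}(ii). The action of $\C^\times$ on $B_T$ rescales $\zeta_z$ non-trivially, so the map itself has rank $\kappa(T,L)+1$.
\end{proof}

Lemma \ref{lem:normal} and Propositions \ref{pro:complete} and \ref{pro:rank} give the three conditions of Theorem \ref{thm:criterion}. That theorem and Step 1 of its proof now yield:

\begin{thm}\label{thm:proper}
Let $S$ be the coarse space of a proper Deligne--Mumford stack with a Calabi--Yau family, and assume that $L$ descends to $S$. Then $L$ is semiample on $S$, and the periods define a marking of $\Spec R(S)$.\qed
\end{thm}

In particular, Corollary \ref{cor:proper} holds.

\section{Reduction to proper bases}\label{sec:general}

Fix $n$, $r$ and $v$. A \emph{polarised Calabi--Yau pair} is a connected projective slc pair $(X,\Delta)$ of dimension $n$, with $r\Delta$ integral and $K_X+\Delta\sim_\Q0$, together with an ample integral divisor $D\geq0$ of volume $v$ such that $(X,\Delta+tD)$ is slc for some $t>0$. We use the following boundedness and properness results; see \cite[Theorem 1.7]{Bir23}, \cite{KX20} and \cite[Theorem 1.14]{Bir22}.

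\begin{thm}\label{thm:birkar}
There are a rational number $\varepsilon>0$ and an integer $k>0$, depending only on $n,r,v$, such that:
\begin{enumerate}
\item[(i)] for every polarised Calabi--Yau pair, $(X,\Delta+\varepsilon D)$ is slc;
\item[(ii)] a polarised Calabi--Yau pair over the generic point of a smooth curve germ extends, after a finite base change, to a locally stable family of such pairs in which $K_X+\Delta\sim_\Q0$ and $kD$ is Cartier.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:compactify}
Let $f\colon X\to\cS$ be a Calabi--Yau family over a connected algebraic stack. Then there are morphisms
$$\cS\xleftarrow{\ p\ }\cU\xrightarrow{\ h\ }\cN$$
such that $p$ is smooth and representable with non-empty irreducible fibres, $\cN$ is a proper Deligne--Mumford stack with a Calabi--Yau family, and the two induced families over $\cU$ are isomorphic.
\end{lem}

\begin{proof}
Choose an $f$-very ample line bundle without higher cohomology on the fibres, and let $v$ be its degree on them. The divisors in its fibrewise linear systems form a projective bundle over $\cS$. Let $\cU$ be the locus of divisors $D$ for which $(X_s,\Delta_s+\varepsilon D)$ is slc. This is an open condition, and it holds for general $D$ by Bertini's theorem. So $p$ has the required properties.

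Let $\cN'$ be the stack of Calabi--Yau families of index $r$ and relative dimension $n$, equipped with a relatively ample effective relative Cartier divisor $D'$ of degree $k^nv$ such that all pairs $(X_s,\Delta_s+\frac\varepsilon kD'_s)$ are slc.

These are stable pairs of fixed volume with coefficients in a fixed finite set, so they are bounded by \cite[Theorem 1.1]{HMX18}. Embed them by a fixed multiple of $D'$, and parametrise $X$, $D'$ and $\theta$ by Hilbert and Hom schemes. This presents $\cN'$ as an algebraic stack of finite type. Stable pairs have finite automorphism groups and unique stable limits \cite{Kol23}, so $\cN'$ is a separated Deligne--Mumford stack.

Taking $D'=kD$ defines a morphism $\cU\to\cN'$. Let $\cN$ be its scheme-theoretic image. To prove that $\cN$ is proper, it suffices to check the valuative criterion for curve germs whose generic point lifts to $\cU$.

For such a germ, take the family given by Theorem \ref{thm:birkar}(ii). The divisor $r(K_X+\Delta)$ is linearly equivalent to a vertical integral divisor which is relatively $\Q$-trivial. This is an integral multiple of the special fibre, as that fibre is connected and reduced. So $\theta$ extends, and we obtain the required morphism to $\cN$.
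\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\cS$ is connected, and we apply Lemma \ref{lem:compactify}. Let $N$ be the coarse space of $\cN$, and increase $r$ so that the Hodge bundle descends to $N$. By Theorem \ref{thm:proper} it is semiample there, and the cone $C=\Spec R$, where $R=R(N)$, is marked by the periods. It remains to find enough elements of $R$ whose pullbacks to $\cU$ descend to $\cS$.

\medskip
\emph{Step 1.}
The Hodge bundle on $\cU$ is pulled back from $\cS$. So differentiation along the fibres of $p$ defines an ordinary derivation
$$\delta=d_{\cU/\cS}\circ h^*\colon R\to\bigoplus_{m\geq0}H^0\big(\cU,\Omega^1_{\cU/\cS}\otimes L^m\big).$$
Let $M$ be the $R$-submodule generated by its image. It is finite, since $R$ is finitely generated. We claim that $\delta\colon R\to M$ is compatible.

Choose a smooth surjection $U\to B_\cU$ from an affine scheme. Let $\rho\colon U\to C$ be the induced morphism, and let $\cF$ be the pullback of $\Omega^1_{\cU/\cS}$, so that $M\subseteq H^0(U,\cF)$. Regard a period $g$ as a function on an analytic open set $O\subseteq C^\times$. By Remark \ref{rem:local}, its pullback to $\rho^{-1}(O)$ locally comes from $B_\cS$. Hence the section $\delta(g)$ of $M^\an$ maps to zero in $H^0(\rho^{-1}(O),\cF^\an)$.

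To see that $\delta(g)$ itself vanishes, extend $\rho$ to a projective morphism $\bar\rho\colon\overline U\to C$, where $j\colon U\to\overline U$ is an open immersion. Choose a coherent extension $\overline\cF\subseteq j_*\cF$ of $\cF$ which contains the generators of $M$. By GAGA, $M^\an$ embeds in $\bar\rho^\an_*\overline\cF^\an$. No associated point of $\overline\cF$ lies in $\overline U\setminus U$, so $\overline\cF^\an$ has no nonzero local section supported there. Thus $\delta(g)=0$, which proves the claim.

\medskip
\emph{Step 2.}
By Proposition \ref{pro:kernel}, the ring $R$ is finite over $R'=\ker\delta$. Put $P=\Proj R'$. For sufficiently divisible $m$, the sheaf $A=\OO_P(m)$ is an ample line bundle, and it pulls back to $L^m$ under the natural morphism $N\to P$.

A function on $\cU$ killed by $d_{\cU/\cS}$ comes from $\cS$. Indeed, smooth-locally on $\cS$ we may choose a section of $p$ and subtract the value of the function along it. By Taylor expansion, the difference vanishes near the section. It then vanishes everywhere, since $p$ is flat with integral fibres.

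Consequently, the pullbacks to $\cU$ of the elements of $R'$ descend to $\cS$. As $p$ is surjective, those of positive degree have no common zero on $\cS$. They define a morphism $\psi\colon\cS\to P$ with $\psi^*A\simeq L^m$. This proves (i).

\medskip
\emph{Step 3.}
In the situation of (ii), lift the generic point of $Y$ to $\cU$. Since $\cN$ is proper, there is a smooth projective alteration $Y'\to Y$ on which this lift extends to a morphism $Y'\to\cN$. The family induced from $\cN$ and the base change of the given fibration have the same generic fibre, hence the same moduli b-divisor.

By Lemma \ref{lem:normal}, this b-divisor descends to $Y'$, where it equals $\frac1rL_{Y'}$. The morphisms $Y'\to N\to P$ and $Y'\to Y\to P$ agree, so $L^m_{Y'}$ is the pullback of $\psi_Y^*A$. Moduli b-divisors commute with surjective base change \cite[Proposition 3.1]{Amb05}, and (ii) follows by pushing forward.
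\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BB}]
The morphism $\psi$ of Theorem \ref{thm:main} factors through $S$. Suppose that $S\to P$ contracts a curve. By part (ii), the family over a cover of that curve has trivial moduli part. It is then isotrivial by \cite[Theorem 3.3]{Amb05}, contrary to the assumption. So $S\to P$ is quasi-finite and separated.

By Zariski's main theorem, $S$ is an open subscheme of a scheme finite over $P$. Let $\overline S$ be the scheme-theoretic closure of $S$ in it. The pullback of $A$ to $\overline S$ is ample and satisfies (i) and (ii).
\end{proof}

\end{document}
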